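# Wild ramification and an effective vanishing cycles formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saïdi's vanishing cycles formula computes the genus of a singularity in a Galois cover of degree $p$ from normal forms of the cover on the boundaries. We give an explicit formula for every finite separable cover of curves over a non-archimedean field. The boundary terms are read off from one polynomial per curve, which depends neither on the model nor on the valuation. This polynomial also locates the vanishing cycles. For a cover of the line of degree $n$ and genus $\gamma$ we exhibit $O(n^3(\gamma+1)^4)$ points whose convex hull supports a semi-stable model of the cover, and we give equations for its components. For abelian covers of the line we deduce the character of the inertia group on the vanishing cycles.

## 0. Introduction.

Let $R$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with algebraically closed residue field. For a Galois cover of degree $p$ between formal germs of $R$-curves with reduced special fibres, Saïdi proved in [Sa], 2.4, that
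$$2g_y-2=p(2g_x-2)+d_\eta-d_s ,$$
where $d_s$ is read off from normal forms of the Kummer equation on the boundaries. We prove an explicit formula of this kind for covers of any degree, Galois or not, with no assumption on the characteristic or on the special fibres. It also shows where the vanishing cycles lie and which curves carry them.

Let $Y$ be a curve of genus $\gamma$ over an algebraically closed non-archimedean field $C$. Let $T:Y\to\mathbb P^1$ be separable of degree $n$, and let $P$ be a pole of $T$. For a variable point $y$, let $h_y$ be a non-zero function which vanishes at $P$ and has no pole outside $y$. It can be found, rationally in $y$, by linear algebra. With $t=T-T(y)$, its characteristic polynomial over $C(T)$ has the form
$$F=Z^n+\sum_{i,j}c_{ij}(y)\,t^{-j}Z^{n-i},\qquad c_{ij}\in C(Y).$$
For a point $w$ of type 2 of the Berkovich curve $Y$, let $\rho(w)$ be the radius of $T(w)$. Let $e(w,r)$ be the largest $i$ which maximises $\max_j(|c_{ij}(w)|r^{-j})^{1/i}$, and put
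$$I_Y(w)=\int_0^{\rho(w)}\Bigl(1-\frac1{e(w,r)}\Bigr)\frac{dr}r .$$

**Theorem (2.2, 2.3, 2.4).**

*a) Suppose that $T$ factors through $f:Y\to X$. Let $U\subset X$ be a wide open subset, for instance a formal fibre, and let $V$ be a component of $f^{-1}(U)$, of degree $N$ over $U$. Then*
$$2g_V-2=N(2g_U-2)+d_\eta-d_s,\qquad d_s=\sum_b\bigl(\partial_b(I_Y-I_X\circ f)-N_b+1\bigr).$$
*Here $b$ runs through the ends of $V$, $N_b$ is the local degree, and $\partial_b$ is the inward slope. The slopes are explicit linear combinations of orders of vanishing (formula (4) below).*

*b) Let $\Sigma\subset\mathbb P^1(C)$ consist of $\infty$, the branch points of $T$, and the zeros of the non-zero coefficients of the characteristic polynomials of the $c_{ij}$. Let $\Gamma$ be its convex hull. Then $Y\setminus T^{-1}(\Gamma)$ is a disjoint union of open discs, and an explicit subdivision of $\Gamma$ gives a semi-stable model of $Y$. One can choose $h_y$ so that $|\Sigma|=O(n^3(\gamma+1)^4)$.*

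*c) Up to a purely inseparable morphism, each component of this model is the normalisation of a component of the reduction of $F=0$, for a suitable $y$ and after rescaling $t$ and $Z$.*

With the different in place of $I_Y-I_X\circ f$, the identity in a) is known for all covers, by Kato [Ka] and Cohen, Temkin and Trushin [Co-Te-Tr]; see also [Hu]. The different is evaluated there by means of a parameter on the boundary upstairs, which has to be found for each boundary. Saïdi's explicit version was extended to groups of type $(p,\dots,p)$ in [Sa-Wi]. The relation between the different and the degrees of discs is part of Temkin's theory of profile functions [Te]. The new point here is that these degrees are given everywhere on $Y$ by finitely many rational functions (1.4). For $Y=\mathbb P^1$ this is the usual Newton polygon computation (compare [Fa]).

For Galois covers of degree prime to $p$, the branch points alone have property b). In the wild case, explicit procedures for finding the missing points were given by Lehr and Matignon [Le-Ma] and Arzdorf [Ar] for $p$-cyclic covers, by Fiore and Yelton [Fi-Ye] for hyperelliptic curves, and by Ossen [Os] for all covers of degree $p$. The idea of expanding at a variable point comes from [Le-Ma]. We know of no earlier statement like b) in arbitrary degree.

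Section III returns to Galois covers of the line. In degree $p$ the vanishing cycles are counted by the zeros of a single derivative of $u^{1/p}$, with no boundary term (3.1.2). For abelian covers we compute the trace of every element of the inertia group (3.2.2); the dimension is the trace of the identity.

There are two limitations. The covers must come from algebraic curves, as those of [Sa] do by [Sa], 2.3.2. Also, for non-abelian covers we obtain the semi-stable model and its components, but no closed formula for the traces.

## I. Kernels and the different.

**1.1.** The field $C$ is algebraically closed and complete for a non-trivial non-archimedean absolute value. Its ring of integers is $\mathcal O$ and its residue field is $k$. A *curve* is smooth, projective and connected over $C$, and is identified with its Berkovich space. We use the standard consequences of the semi-stable reduction theorem (cf. [Bo-Lu] and [Co-Te-Tr], §3). We keep $Y,\gamma,T,n,P$ as in the introduction.

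Let $w\in Y$ be of type 2, and put $\rho(w)=\min_{a\in C}|(T-a)(w)|$. The residue field $\kappa(w)$ is the function field of a $k$-curve, whose places correspond to the branches issuing from $w$. Almost all branches lead into open discs, the *residue discs* at $w$. Choose a rational function $\zeta$ with $|\zeta(w)|=1$ whose reduction is a separating element of $\kappa(w)$. For almost every residue disc $D$, and for $y\in D(C)$:

- $\zeta-\zeta(y)$ identifies $D$ with the open unit disc;
- $T$ maps $D$ finitely onto an open disc of radius $\rho(w)$;
- each of finitely many given rational functions has the same absolute value on $D$ as at $w$.

For a finite separable morphism $f$ of curves put $\mathfrak d_f=-\log\delta_f\ge0$, where $\delta_f$ is the different function. It is additive in towers, it is continuous and piecewise affine on segments, and
$$\mathfrak d_T(w)=\log\frac{\rho(w)}{|(dT/d\zeta)(w)|}\tag{1}$$
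([Co-Te-Tr], §2.4 and §4).

**1.2. Lemma.** *Let $\Delta\subset Y\times Y$ be the diagonal and put $L=(\gamma+1)^3+\gamma$. There is a non-zero rational function $h$ on $Y\times Y$ with*
$$\operatorname{div}h\ \ge\ Y\times P-(\gamma+1)\Delta-L\,(P\times Y).$$
*It can be taken over any field of definition of $(Y,P)$.*

**Proof.** Put $m=\gamma+1$ and $\mathcal E=\mathrm{pr}_{1*}\mathcal O_{Y\times Y}(m\Delta-Y\times P)$. Taking polar parts along $\Delta$ gives an exact sequence
$$0\to\mathcal E\to\mathcal P\to H^1(Y,\mathcal O_Y(-P))\otimes\mathcal O_Y .$$
The bundle $\mathcal P$ is filtered with graded pieces $\omega_Y^{-i}(-P)$, $1\le i\le m$. So it has rank $m$ and degree $-(\gamma-1)m(m+1)-m\ge-m^3$. The last term is trivial of rank $\gamma$, so its subsheaves have degree $\le0$. Hence $\mathcal E\neq0$ and $\deg\mathcal E\ge-m^3$. By Riemann–Roch, $\mathcal E(LP)$ has a non-zero section. ∎

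**1.3.** We call $h$ a *kernel*. For $y\in Y(C)$ with $T(y)\ne\infty$, the function $h_y=h(y,\cdot)$ vanishes at $P$ and has no pole outside $y$. It is non-zero for almost all $y$. Define
$$F=\prod_{T(y')=T(y)+t}\bigl(Z-h(y,y')\bigr)=Z^n+\sum_{i=1}^nF_iZ^{n-i}.$$
Each $F_i$ is a rational function of $(y,T')\in Y\times\mathbb P^1$, where $T'=T(y)+t$. Its poles have order at most $\gamma+1$ along the graph of $T$ and at most $nL$ along $P\times\mathbb P^1$, and there are no others. So $t^{\gamma+1}F_i$ is a polynomial in $T'$ of degree $\le\gamma+1$, whose coefficients have polar divisor at most $nLP+(\gamma+1)T^*\infty$. Substituting $T'=T+t$ gives
$$F_i=\sum_{j=0}^{\gamma+1}c_{ij}(y)\,t^{-j},$$
where $c_{ij}\in C(Y)$ is regular outside $T^{-1}(\infty)$ and has degree at most $n(L+2\gamma+2)$.

For any $w\in Y$ with $T(w)\ne\infty$ and any $r>0$, put $|F_i|_{w,r}=\max_j|c_{ij}(w)|r^{-j}$. As in the introduction, $e(w,r)$ is the largest $i$ which maximises $|F_i|_{w,r}^{1/i}$.

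**1.4. Proposition.** *Let $D\subset Y$ be an open disc which $T$ maps finitely onto an open disc of radius $\rho$ in $\mathbb A^1$. Let $y\in D(C)$ with $h_y\neq0$, and let $0<r<\rho$. Then the connected component of $\{|T-T(y)|\le r\}$ containing $y$ has degree $e(y,r)$ over its image.*

**Proof.** Both numbers are step functions of $r$ with jumps in $|C^\times|$, so we may assume $r\in|C^\times|$. Identify $D$ with $\{|\zeta|<1\}$, with $y$ at the origin, and let $\xi_s$ be the boundary point of $\{|\zeta|\le s\}$. The component in question is a disc $\{|\zeta|\le s\}$ with $s<1$. Its only point above the boundary point $\eta$ of $\{|t|\le r\}$ is $\xi_s$. So its degree is the local degree of $T$ at $\xi_s$.

Let $\nu(s)$ be the number of poles minus the number of zeros of $h_y$ in $\{|\zeta|\le s\}$. All poles of $h_y$ are at $y$, and its zero $P$ lies outside $D$. Hence $\nu(s)\ge1$. Since $-\nu(s)$ is the slope of $\log|h_y(\xi_s)|$ with respect to $\log s$, the function $s\mapsto|h_y(\xi_s)|$ is strictly decreasing.

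Let $w'\neq\xi_s$ be another point above $\eta$. For some $s'\in|C^\times|$ with $s<s'<1$, it lies in $Y\setminus\{|\zeta|<s'\}$. This is an affinoid with Shilov boundary $\{\xi_{s'}\}$, and $h_y$ is regular on it. By the maximum principle,
$$|h_y(w')|\le|h_y(\xi_{s'})|<|h_y(\xi_s)|.$$

Over the completed residue field of $\eta$, the roots of $F$ have absolute values $|h_y(w')|$, where $w'$ runs through the points above $\eta$, counted with their local degrees. So the local degree at $\xi_s$ is the number of roots of maximal absolute value. By the Newton polygon this number is $e(y,r)$. We also obtain
$$\max_i|F_i|_{y,r}^{1/i}=|h_y(\xi_s)|.\tag{2}$$
∎

**1.5. Proposition.** *Let $w\in Y$ be of type 2.*

*a) On $(0,\rho(w))$ the function $e(w,\cdot)$ is non-decreasing and equals $1$ near $0$. Moreover $\mathfrak d_T(w)=I_Y(w)$.*

*b) Suppose that $e(w,\cdot)$ jumps from $i$ to $i'$ at $r_0<\rho(w)$. Let $j$ be the index of the dominant term of $F_i$ just before $r_0$, and $j'$ that of $F_{i'}$ just after $r_0$. Then $ji'-j'i>0$ and*
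$$r_0^{\,ji'-j'i}=\bigl|c_{ij}(w)^{i'}/c_{i'j'}(w)^{i}\bigr| .$$

**Proof.** Choose $\zeta$, $D$ and $y$ as in 1.1, with the $|c_{ij}|$ and $|dT/d\zeta|$ constant on $D$, and normalise $\zeta(y)=0$. Then $h_y\ne0$ and $e(w,r)=e(y,r)$, so 1.4 applies.

Write $t=\sum_{l\ge1}a_l\zeta^l$ on $D$. We have $|a_1|=|(dT/d\zeta)(w)|\neq0$. The disc of radius $s$ maps onto the disc of radius $r(s)=\max_l|a_l|s^l$, with degree $d\log r/d\log s$. By 1.4 this degree is $e(w,r)$, which gives the first assertion.

Now $r(s)=|a_1|s$ for small $s$, and $r(s)\to\rho(w)$ as $s\to1$. Hence
$$\log\frac{\rho(w)}{|a_1|}=\int_0^1\bigl(e(w,r(s))-1\bigr)\frac{ds}s=\int_0^{\rho(w)}\Bigl(1-\frac1{e(w,r)}\Bigr)\frac{dr}r .$$
By (1) this proves a).

Differentiating the logarithm of (2) with respect to $\log r$ shows that $j$ and $j'$ are the values of $\nu$ just before and just after the jump. So $j\ge j'\ge1$, while $i'>i$. The continuity of (2) at $r_0$ gives
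$$(|c_{ij}(w)|r_0^{-j})^{1/i}=(|c_{i'j'}(w)|r_0^{-j'})^{1/i'},$$
which is b). ∎

**1.6. Examples.** Assume that $C$ has mixed characteristic $(0,p)$.

1) Let $Y=\mathbb P^1$, $T=z^p$ and $h=1/(z'-z)$. Then $F_i=-\binom pi z^{p-i}t^{-1}$. The function $e$ jumps from $1$ to $p$ at $r=|p|^{p/(p-1)}|T|$.

2) Let $Y$ be the elliptic curve $z^2=u(T)$, with $u$ a monic cubic. Write $u,u',u'',z$ for values at $y$, and $z'$ for the value of $z$ at $y'$. One can take $h=(zz'+u+u't/2)/t^2$. Then
$$F_1=-2u\,t^{-2}-u'\,t^{-1},\qquad F_2=-\tfrac14(2uu''-u'^2)\,t^{-2}-u\,t^{-1}.$$
Up to a constant, $c_{22}$ is the 3-division polynomial.

## II. Computation and location of vanishing cycles.

**2.1.** A *wide open* $V\subset Y$ is a connected component of the complement of a finite non-empty set of points of type 2. Its *ends* are the branches at these points which lead into $V$. Its genus is defined by
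$$\chi(V)=2-2g_V-\#\{\text{ends}\},$$
where $\chi$ is the Euler characteristic of the cohomology with coefficients in $\overline{\mathbb Q}_\ell$, $\ell\neq\operatorname{char}k$. A wide open of genus $0$ with one end (resp. two ends) is an open disc (resp. an open annulus).

Suppose that $Y$ comes from a normal curve over a complete discrete valuation ring with algebraically closed residue field, and let $y$ be a closed point of the special fibre. The formal fibre at $y$, taken over $C$, is a finite disjoint union of wide opens. Its $H^1$ is the space of vanishing cycles at $y$ ([Be]). If the special fibre is reduced, the formal fibre is connected, its ends are the branches at $y$, and its genus is the number $g_y$ of [Sa] (cf. [Bo-Lu]).

For an end $b$, let $\partial_b$ be the slope in the direction pointing into $V$, for the usual logarithmic metric. For a rational function $c\ne0$ put $\operatorname{ord}_bc=-\partial_b\log|c|$. This is the order along $b$ of the reduction of a suitable scalar multiple of $c$.

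Let $f:Y\to X$ be a finite separable morphism of curves, $U\subset X$ a wide open, and $V$ a component of $f^{-1}(U)$, of degree $N$ over $U$. Let $d_\eta$ be the degree of the ramification divisor of $f$ in $V$. We quote the Riemann–Hurwitz formula for wide opens ([Co-Te-Tr], §6; cf. [Ka]):
$$\chi(V)=N\chi(U)-d_\eta+\sum_b\partial_b\mathfrak d_f .\tag{3}$$

We now attach a number $m_b$ to each end $b$. Near $b$ the functions $\log|c_{ij}|$ are affine, and $\rho=|T-a|$ for a suitable $a\in C$. The list of quadruples $(i,j,i',j')$ occurring in 1.5 b) is determined by finitely many linear inequalities between the $\log|c_{ij}|$ and $\log\rho$. It is therefore constant near $b$. Summing over this list, put
$$m_b=\sum\Bigl(\frac1i-\frac1{i'}\Bigr)\left(\frac{i'\operatorname{ord}_bc_{ij}-i\operatorname{ord}_bc_{i'j'}}{ji'-j'i}-\operatorname{ord}_b(T-a)\right).\tag{4}$$

**2.2. Theorem.** *Let $f$, $U$, $V$ be as above. Choose a separable function $T$ on $X$, regard it also as a function on $Y$, and choose kernels on $X$ and on $Y$. Then*
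$$2g_V-2=N(2g_U-2)+d_\eta-d_s,\qquad d_s=\sum_b\bigl(m_b-N_b\,m_{f(b)}-N_b+1\bigr).$$
*The numbers $m_b=\partial_bI_Y$ and $m_{f(b)}=\partial_{f(b)}I_X$ are given by (4).*

**Proof.** By 1.5 a),
$$I_Y=\sum\Bigl(\frac1i-\frac1{i'}\Bigr)\log\frac{\rho}{r_0},$$
the sum being over the jumps. Substituting the value of $r_0$ from 1.5 b) and differentiating gives $\partial_bI_Y=m_b$. The same holds on $X$.

By 1.5 a) and additivity, $\mathfrak d_f=I_Y-I_X\circ f$ at the points of type 2. Hence $\partial_b\mathfrak d_f=m_b-N_bm_{f(b)}$. Insert this in (3), and use that $\sum_bN_b$ is $N$ times the number of ends of $U$. ∎

For example, take $p=2$ and $u=1+T^3$ in 1.6, 2), and let $U$ be the open unit disc. There is one quadruple, $(1,2,2,2)$. The orders of $c_{12}$, $c_{22}$ and $T$ are $0$, $8$ and $2$. Thus $m_b=-3$, $d_s=-4$ and $g_V=1$, in agreement with [Sa], 3.1.1.

We next determine where the vanishing cycles are. Let $Q_{ij}$ be the characteristic polynomial of $c_{ij}$ over $C(T)$; its coefficients lie in $C[T]$. Let $\Sigma\subset\mathbb P^1(C)$ be any finite set of at least three points which contains $\infty$, the branch points of $T$, and the zeros of all non-zero coefficients of all the $Q_{ij}$. Let $\Gamma$ be its convex hull.

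For a kernel as in 1.2, the coefficients of $Q_{ij}$ have degree at most $\deg c_{ij}\le n(L+2\gamma+2)$. There are at most $n(\gamma+2)$ pairs $(i,j)$, so one can take $|\Sigma|=O(n^3(\gamma+1)^4)$. The definition of $\Sigma$ is algebraic. For a cover defined over a number field, the same set therefore serves at every finite place.

**2.3. Theorem.**

*a) Every connected component of $Y\setminus T^{-1}(\Gamma)$ is an open disc.*

*b) There is a finite set $\mathcal V\subset\Gamma$ of points of type 2, determined by $\Gamma$ and the Newton polygons of the $Q_{ij}$, such that the normalisation in $Y$ of the semi-stable model of $\mathbb P^1$ with vertex set $\mathcal V$ is semi-stable. Any larger finite set of points of type 2 of $\Gamma$ has the same property.*

**Proof.** a) Let $D$ be a component of $\mathbb P^1\setminus\Gamma$. It is an open disc, of radius $\rho_0$ say. Let $V$ be a component of $T^{-1}(D)$, of degree $N$.

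The coefficients of $Q_{ij}$ have constant absolute value on $D$. So $|c_{ij}|$ takes finitely many values on $V$, and by continuity it is constant. Thus $e(w,r)=e(r)$ does not depend on $w\in V$, and
$$\mathfrak d_T(w)=\int_0^{\rho(w)}\Bigl(1-\frac1{e(r)}\Bigr)\frac{dr}r$$
at the points of type 2 of $V$.

Let $e_0$ be the value of $e(r)$ just below $\rho_0$. At an end $b$ of $V$ we have $\partial_b\log\rho=-N_b$, so $\partial_b\mathfrak d_T=-N_b(1-1/e_0)$. Since $d_\eta=0$, formula (3) gives
$$\chi(V)=N/e_0>0 .$$
Hence $V$ has genus $0$ and one end.

b) We construct $\mathcal V$ in three steps.

1. Take the points at which $\Gamma$ branches. On each remaining open segment, $\log\rho$ is an affine coordinate.
2. Add finitely many points so that, on each remaining open segment, the non-zero absolute values of the roots of each $Q_{ij}$ are monomials in $\rho$, any two of which are equal everywhere or nowhere.
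3. On each such segment, substitute one of these monomials for each non-zero $|c_{ij}|$ in the definition of $I_Y$, in all possible ways. This gives finitely many piecewise affine functions of $\log\rho$. Add their break points.

All these points are of type 2. Let $A$ be an open annulus whose skeleton is contained in one of the final segments, and let $V$ be a component of $T^{-1}(A)$, of degree $N$. The non-zero coefficients of the $Q_{ij}$ are units on $A$, so their absolute values factor through the retraction onto the skeleton. Since $V$ is connected, step 2 shows that each non-zero $|c_{ij}|$ is given on all of $V$ by a single one of the monomials. By step 3 and 1.5, $\mathfrak d_T$ is then a single affine function of $\log\rho$ on the part of $V$ above the skeleton.

The ends of $V$ above either end of $A$ have total degree $N$. So their contributions to (3) cancel, and $\chi(V)=0$. As $V$ has at least two ends, it is an annulus.

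The other components of $\mathbb P^1\setminus\mathcal V$ are discs which are disjoint from $\Gamma$ or contain one point of $\Sigma$. The former are covered by a). Each of the latter is the union of a very small disc around that point and an annulus as above. The preimage of the small disc is a union of discs, so the preimage of the whole disc is one too.

Thus every formal fibre of the normalised model is an open disc or an open annulus, and the model is semi-stable ([Bo-Lu]). The argument is unchanged if $\mathcal V$ is enlarged. ∎

The polynomial $F$ also gives the components of this model.

**2.4. Proposition.** *Let $y\in Y(C)$ with $T(y)\notin\Sigma$. Let $D$ be the component of $Y\setminus T^{-1}(\Gamma)$ containing $y$, and $w$ its boundary point. Multiply $t$ and $h_y$ by constants so that $\rho(w)=1$ and $\max_i|F_i|_{y,1}=1$. Then the reduction $\bar F\in k(t)[Z]$ of $F$ at $y$ has exactly one monic irreducible factor $F_0$ which does not lie in $k[Z]$. The field $\kappa(w)$ is a purely inseparable extension of $k(t)[Z]/(F_0)$.*

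**Proof.** The $|c_{ij}|$ are constant on $D$, so $h_y\ne0$. By (2) and the maximum principle, $|h_y(w)|=1$ and $|h_y|\le1$ on $Y\setminus D$. The polynomial $\bar F$ is a product of powers of the minimal polynomials of the reductions of $h_y$ at the points $w'$ above $T(w)$.

If $w'\ne w$, this reduction has no pole, because $|h_y|\le1$ near $w'$. So it is constant. At $w$, the reduction $\bar h$ has exactly one pole, at the place $\bar y$ corresponding to $D$. This proves the first assertion.

By 1.4, the ramification index of $\bar y$ over $k(t)$ is the value of $e(w,r)$ just below $\rho(w)$. It is the same for almost all places of $\kappa(w)$, so it equals the inseparable degree of $\kappa(w)/k(t)$. Consequently the ramification index of $\bar y$ over $k(t,\bar h)$ equals the inseparable degree over that field. But $\bar y$ is totally ramified over $k(t,\bar h)$, being the only pole of $\bar h$. So the extension is purely inseparable. ∎

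## III. Abelian covers of the line.

Let $K$ be a complete discretely valued field with algebraically closed residue field of characteristic $p>0$. Let $C$ be its completed algebraic closure and $G_K$ its absolute Galois group. Let $T:Y\to\mathbb P^1$ be a geometrically connected Galois cover over $K$, with group $G$. Every eigenspace in the cohomology of an abelian cover comes from a faithful character of a cyclic quotient, so we assume that $G$ is cyclic.

For $v\in\mathbb P^1$ of type 2 and $w$ above $v$, put
$$\beta(v)=\int_0^{\rho(w)}\mathbf 1_{\,e(w,r)>1}\,\frac{dr}r .$$
By 1.4, the value of $e(w,r)$ just below $\rho(w)$ is the order of the inertia group of $w$, which is a $p$-group. So $\beta(v)=0$ if and only if this group is trivial.

On a thin annulus along a branch of local degree $N_b$, the map $T$ has a dominant monomial of degree $\pm N_b$. Hence $\beta>0$ along that branch if and only if $p$ divides $N_b$.

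**3.1.** We first take $K$ of characteristic $0$, containing a primitive $p$-th root of unity $\zeta_p$, and put $\lambda=\zeta_p-1$. Let $Y$ be given by $z^p=u(T)$, where $u$ is a polynomial of degree $d\ge1$ whose roots have multiplicities prime to $p$. Let $u_0$ be the radical of $u$, and let $q\ge1$ be a power of $p$ with $q>d/p$. Put
$$W=\frac1{q!\,z}\,\frac{d^qz}{dT^q},\qquad \Phi=u_0^{\,q}\,W .$$
At a root of $u$ of multiplicity $l$, the rational function $W$ has a pole of order exactly $q$, with leading coefficient $\binom{l/p}{q}$. So $\Phi$ is a polynomial prime to $u$.

**3.1.1. Proposition.** *At every point of type 2,*
$$\beta=\max\bigl(0,\ \log\rho+q^{-1}\log|W/\lambda|\bigr).$$

**Proof.** Take $y$ in a residue disc as in the proof of 1.5, on which $|u|$ and $|W|$ are also constant, and put $a=T(y)$. Let $r<\rho$ be an element of $|C^\times|$ such that the cover splits over $\{|t|<r\}$. It suffices to show that $|W(a)|r^q\le|\lambda|$, with equality if $e(y,r)=p$.

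Rescale $t$ so that $r=1$. Then $u_1=u(a+t)/u(a)$ has reduction $1$. As in [Le-Ma], there is $H\in\mathcal O[t]$ of degree $\le d/p$ such that $E=u_1-H^p$ has no monomial of degree divisible by $p$. Indeed, the coefficients $H_l$ must satisfy equations
$$H_l^p+p\cdot(\text{an integral form of degree }p)=(\text{coefficient of }t^{pl}\text{ in }u_1).$$
There are as many equations as unknowns, so the homogenised system has a solution in projective space. Reduction shows that this solution is finite and integral. Note that $\bar H=1$ and $|E|<1$, where $|E|$ is the Gauss norm.

Put $S=z/z(y)$, so that $S^p=u_1$. Suppose $|E|>|\lambda|^p$, and choose $c$ with $|c|^p=|E|$. Then $(S-H)/c$ reduces to a $p$-th root of the reduction of $E/c^p$, which is not a $p$-th power in $k(t)$. The preimage of $\{|t|<1\}$ would then be connected, a contradiction. So $|E|\le|\lambda|^p$.

Therefore $x=(S-H)/\lambda$ is integral over $\mathcal O[t]$, and it lies in $\mathcal O[[t]]$. Its reduction satisfies $\bar x^p-\bar x=E_0$, where $E_0$ is the reduction of $E/\lambda^p$. Since $q>\deg H$, the coefficient of $t^q$ in $S$ is $\lambda$ times that in $x$. This gives the inequality.

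If $e(y,1)=p$, the preimage of $\{|t|\le1\}$ is a closed disc. So the curve $\bar x^p-\bar x=E_0$ is connected of genus $0$, which forces $E_0=\alpha t$ with $\alpha\ne0$. Then $\bar x$ equals $-\sum_{l\ge0}(\alpha t)^{p^l}$ up to a constant, and its coefficient of $t^q$ is non-zero. ∎

**3.1.2. Corollary.** *Let $U\subset\mathbb A^1$ be a bounded wide open, and assume that the cover splits over no end of $U$. Put $V=T^{-1}(U)$. Then, counting zeros with multiplicity,*
$$\dim H^1(V)=\dim H^1(U)+\frac{p-1}q\,\#\{\text{zeros of }\Phi\text{ in }U\}.$$

**Proof.** Let $n_0$ and $n_\Phi$ be the numbers of zeros of $u_0$ and of $\Phi$ in $U$. We have $\mathfrak d_T=(1-1/p)\beta$, and $\beta>0$ near the ends. The inward slopes of $\log\rho$ at the ends of $U$ add up to $-\chi(U)$. Those of $\log|W|$ add up to $qn_0-n_\Phi$. So (3) gives
$$\chi(V)=p\chi(U)-(p-1)n_0+(p-1)\Bigl(-\chi(U)+n_0-\frac{n_\Phi}q\Bigr)=\chi(U)-\frac{p-1}q\,n_\Phi .$$
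Both $U$ and $V$ are connected, and the result follows. ∎

For a cover of a smooth germ with one branch upstairs, this reads $2g_y=(p-1)n_\Phi/q$.

**3.2. The Galois action.** We return to an arbitrary cyclic group $G$ and an arbitrary $K$ as above. Fix a faithful character $\psi$ of $G$. Let $U\subset\mathbb A^1$ be a bounded $G_K$-stable wide open, for instance the formal fibre of a smooth point or of a double point, and put $V=T^{-1}(U)$. Both $G$ and $G_K$ act on $H^*(V)$ by transport of structure.

**3.2.1.** Choose $\Sigma$ and $\mathcal V$ as in 2.3, stable under $G_K$, such that $\mathcal V$ contains the boundary points of $U$ and meets $U$. Let $v\in\mathcal V\cap U$ with $\beta(v)=0$. The branches at $v$, other than the branch $\infty$ which points to infinity, form an affine line $\mathbb A_v$ over $k$. The stabiliser of $v$ in $G_K$ acts on it by affine transformations.

Call a point of $\mathbb A_v$ *free* if the corresponding open disc contains no point of $\mathcal V$ and no branch point. Put
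$$\mu(v)=-2+\sum_b(1+\partial_b\beta),$$
where $b$ runs through the branches at $v$ which are not free, including $\infty$, and slopes are taken away from $v$.

The cover splits over a free disc $D$. Indeed, a component of the preimage is a disc by 2.3. At its end $\partial_b\mathfrak d_T\ge0$, because $\mathfrak d_T$ vanishes above $v$. So (3) forces its degree to be $1$. If $\sigma\in G_K$ stabilises $D$, it permutes the sheets over $D$ as a unique element $\sigma_D\in G$ does. For a Kummer cover, $\sigma_D=\sigma(z(a))/z(\sigma a)$, where $z$ is a branch of the radical on $D$ and $a\in D$.

Suppose that $\sigma$ fixes $v$, that it acts on $\mathbb A_v$ by a translation, and that $\partial_\infty\beta=0$. Then the residual cover is tamely ramified at $\infty$. So there is a unique $\sigma_\infty\in G$ such that $\sigma_\infty^{-1}\sigma$ fixes the points above $\infty$ and acts trivially on their tangent lines.

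**3.2.2. Theorem.** *For every $\sigma\in G_K$,*
$$\operatorname{tr}\bigl(\sigma\mid H^1(V)_\psi\bigr)-\operatorname{tr}\bigl(\sigma\mid H^0(V)_\psi\bigr)=\sum_v\tau_v(\sigma).$$
*The sum is over the $v\in\mathcal V\cap U$ with $\sigma v=v$ and $\beta(v)=0$, and:*

1. *$\tau_v(\sigma)=\mu(v)\,\psi(\sigma_D)$ if $\sigma$ acts trivially on $\mathbb A_v$, where $D$ is any free disc;*
2. *$\tau_v(\sigma)=-\psi(\sigma_D)$ if $\sigma$ acts non-trivially on $\mathbb A_v$ and stabilises a free disc $D$;*
3. *$\tau_v(\sigma)=-\psi(\sigma_\infty)$ if $\sigma$ acts by a non-trivial translation and $\partial_\infty\beta=0$;*
4. *$\tau_v(\sigma)=0$ otherwise.*

**Proof.** In the semi-stable model of 2.3, $V$ is the tube of the union of the components above $\mathcal V\cap U$. So $H^*(V)$ is the cohomology of this union with coefficients in the nearby cycles ([Be]).

No element of $G\times G_K$ exchanges the two branches at a node, because the action on $\Gamma$ fixes $\infty$. Also $K$ contains all roots of unity of $\ell$-power order. So the stalks in degrees $0$ and $1$ at a node cancel in the Grothendieck group, and only the smooth locus contributes. Points with non-trivial stabiliser in $G$ contribute nothing to the $\psi$-part. This removes the components with $\beta(v)>0$ and the specialisations of the ramification points.

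What remains is $\sum_vH^*_c(A_v,\mathcal L_v)$. Here $A_v\subset\mathbb A_v$ is the set of free points, and $\mathcal L_v$ is the rank one $\psi$-part of the residual étale $G$-cover. Only the $v$ fixed by $\sigma$ contribute to the trace.

We claim that $\chi_c(A_v,\mathcal L_v)=-\mu(v)$. Neither side changes when $G$ is replaced by its largest quotient of $p$-power order; for the left side this follows from the Grothendieck–Ogg–Shafarevich formula. The claim is clear for $G=1$, so let $|G|=n>1$ be a power of $p$. Let $\mathfrak d'$ be the different of the subcover of degree $n/p$. The degrees of its discs are $\max(1,e/p)$, so 1.5 gives
$$n\,\mathfrak d_T-\frac np\,\mathfrak d'=\Bigl(n-\frac np\Bigr)\beta .$$
Apply (3) to both covers, over the wide open made of $v$, the free discs and thin annuli along the other branches, and subtract. The Euler characteristics of the $n-n/p$ faithful characters then add up to $-(n-n/p)\mu(v)$. These characters have the same Swan conductors, so their Euler characteristics are equal. This proves the claim.

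If $\sigma$ acts trivially on $\mathbb A_v$, it acts on $\mathcal L_v$ by the scalar $\psi(\sigma_D)$. This gives case 1.

Suppose that $\sigma$ acts by a homothety of ratio $\ne1$. For every $g\in G$, the fixed points of $g\sigma$ on the smooth compactification of the residual cover are then simple. By the Lefschetz formula, the trace of $g\sigma$ on the compactly supported cohomology of the cover of $A_v$ is its number of fixed points above $A_v$. Taking the $\psi$-part gives case 2 if the centre of the homothety is free, and $0$ otherwise.

Finally, suppose that $\sigma$ acts by a non-trivial translation. The quotient map $A_v\to A'$ is an Artin–Schreier cover. Its non-trivial characters $\theta$ have Swan conductor $1$ at $\infty$ and are unramified elsewhere. Since $\sigma^p$ acts on $\mathcal L_v$ by a scalar, $c^{-1}\sigma$ is a descent datum for a suitable constant $c$. Let $\mathcal L'$ be the descended sheaf. Then
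$$H_c^*(A_v,\mathcal L_v)=\bigoplus_\theta H_c^*(A',\mathcal L'\otimes\theta).$$
The operator $c^{-1}\sigma$ acts on the summands by the $p$ distinct $p$-th roots of unity, and trivially for $\theta=1$.

If $\partial_\infty\beta>0$, then $\mathcal L_v$ is wildly ramified at $\infty$, and so is every $\mathcal L'\otimes\theta$. These sheaves therefore all have the same Swan conductors, and the trace is $0$.

If $\partial_\infty\beta=0$, the automorphism $\sigma_\infty^{-1}\sigma$ of the residual cover has order $p$ and fixes the points above $\infty$. So we may take $c=\psi(\sigma_\infty)$, and $\mathcal L'$ is tame at $\infty$. Then $\chi_c(\mathcal L'\otimes\theta)=\chi_c(\mathcal L')-1$ for $\theta\ne1$. The alternating trace is therefore $c$, which is case 3. ∎

**3.2.3. Remark.** The theorem determines the semi-simplification of the vanishing cycles as a representation of $G\times G_K$, and in particular its Swan conductor. Taking for $U$ a large disc, it applies to the cohomology of the affine part of any superelliptic curve, whether or not $p$ divides the degree. For hyperelliptic curves with $p\neq2$ one has $\beta=0$, and the answer depends only on the clusters of branch points and the leading coefficient, as was shown in [Do-Do-Ma-Mo].
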